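\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}

\begin{document}

\title[Embeddability of $2$-complexes in $\R^4$]
{Unitary Representations and Undecidability of the Embedding Problem
for $2$-complexes in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van Kampen's obstruction, and the higher obstructions given by Massey
products on $4$-dimensional thickenings, are known to be incomplete for
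$2$-complexes in $\R^4$. We obtain an obstruction of a different kind from
unitary representations of the fundamental group of the complement, and
use it to prove that no algorithm decides whether a finite $2$-complex
PL embeds into $\R^4$. This remains true for complexes which embed into a
homology $4$-sphere.
\end{abstract}

\maketitle

\section{Introduction} \label{introduction}

For $n\neq 2$, a single cohomology class determines whether a finite
simplicial $n$-complex PL embeds into $\R^{2n}$. This class was found by
Van Kampen \cite{VK}, and Freedman, Krushkal and Teichner \cite{FKT} showed
that it does not suffice for $n=2$. For $2$-complexes $K$ with
$H_1(K;\mathbb{Q})=0$, Krushkal \cite{Kr} defined a sequence of higher
obstructions $o_m(K)$ in terms of thickenings, and proved that they detect
the examples of \cite{FKT}. He expected this sequence to be incomplete as
well, which was confirmed by Avramidi and Nguyen Phan \cite{AN}. Another
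sequence of obstructions was constructed by Arone and Krushkal \cite{AK}.
On the algorithmic side, embeddability into $\R^3$ is decidable
\cite{MSTW}. Matou\v{s}ek, Tancer and Wagner \cite{MTW} proved that
embeddability of $2$-complexes into $\R^4$ is NP-hard, and that
embeddability into $\R^d$ is undecidable in codimension at most one for
$d\geq 5$. To our knowledge, decidability for $2$-complexes in $\R^4$ has
remained open; the question is discussed in \cite{AK}.

We prove that this problem is undecidable. To each system $\cS$ of
Diophantine equations we associate, algorithmically, a finite $2$-complex
$K_{\cS}$ which {\em PL embeds into $\R^4$ if and only if $\cS$ has an
integer solution} (theorem \ref{main}). Every $K_{\cS}$ embeds into a
homology $4$-sphere. It follows that no effectively computable sequence of
obstructions is complete, that there is no computable bound on the
subdivision needed to embed a $2$-complex linearly, and that PL
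embeddability in codimension two is undecidable in every dimension
$d\geq 4$.

The proof rests on a new obstruction, which needs no assumption on
$H_1(K)$. Consider a union of disjoint $2$-spheres in $S^4$, and loops
representing a basis of the first homology of the complement. As in
\cite{FKT}, Stallings' theorem shows that the complement has the nilpotent
quotients of the free group on these loops. We show that, moreover, every
finite-dimensional unitary representation of this free group extends over
the complement. This generalizes a theorem of Gerstenhaber and Rothaus
\cite{GR}. If the extension kills the meridians of the spheres, it is a
representation of $\pi_1(S^4)$, and so it is trivial. In this way one can
detect perfect groups, which are invisible to Massey products.

A reduction from Hilbert's tenth problem was proposed for embeddings in
higher dimensions by Filakovsk\'y, Wagner and Zhechev \cite{FWZ}. As
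Skopenkov \cite{Sk} pointed out, their argument needs a certain linking
number to be $\pm 1$, while only its parity is controlled; see also
\cite{KS}. We meet the same difficulty, and in dimension four we overcome
it (lemma \ref{unit}). The complexes that we use come from balanced
presentations. MacManus and Vankov \cite{MV} recently proved that
triviality of such presentations is undecidable. We do not use their
theorem, since we need presentations which either are Andrews--Curtis
trivial or have a non-trivial unitary representation. Instead, we allow
unknown exponents in the relators, and let the embedding choose them.

Section \ref{complements} collects the facts we need about Van Kampen's
obstruction and about complements of $2$-complexes. The extension theorem
for representations is proved in section \ref{extension}. In section
\ref{obstructions} we associate a $2$-complex to a presentation, and give
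one necessary and one sufficient condition for its embeddability. Section
\ref{examples} contains the examples and the proof of undecidability.
Our results are in the PL category. They do not settle the corresponding
problem for topological embeddings, as explained in section \ref{top}.

\section{Van Kampen's obstruction and complements of $2$-complexes}
\label{complements}

Complexes are finite and maps are PL, unless stated otherwise. A
$2$-complex embeds into $\R^4$ if and only if it embeds into $S^4$, and we
pass freely between the two. The lower central series of a group $\pi$ is
denoted by $\gamma_1\pi=\pi$, $\gamma_2\pi=[\pi,\pi],\ldots$. We write
$\gamma_\omega\pi$ for the intersection of its terms, and
$\bar\pi=\pi/\gamma_\omega\pi$.

Suppose two surfaces in $S^4$ have an isolated intersection point $p$,
interior to both. They meet the boundary of a small star of $p$ in a link of
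two components. Its linking number, defined up to sign, will be called the
{\em multiplicity} at $p$. It equals the algebraic number of intersection
points near $p$ after a small generic perturbation. Since the surfaces
need not be locally flat, the multiplicity may be any integer.

Let $\Delta$ be the $2$-skeleton of the $6$-simplex. Van Kampen \cite{VK}
(see also \cite{FKT}) proved that for any generic map
$\Delta\longrightarrow\R^4$ the total number of intersection points of
vertex-disjoint $2$-simplices is odd. He also constructed a map
$\Delta\longrightarrow\R^4$ whose only singularity is one transverse
intersection point of two such simplices. Denote the image of this map by
$\Delta^{\times}$. Perturbing the composition
$\Delta\longrightarrow\Delta^{\times}\subset\R^4$ gives the following.

\begin{lemma} \label{odd} \sl
For any embedding of $\Delta^{\times}$ into $S^4$, the multiplicity at the
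double point is odd.
\end{lemma}

A {\em face} of a $2$-complex $X$ is a component of the set of points at
which $X$ is locally homeomorphic to $\R^2$. If $X\subset S^4$, each face is
locally flat away from finitely many points. Hence it has a meridian in
$\pi_1(S^4\setminus X)$, well-defined up to conjugation and inversion.

\begin{lemma} \label{complement} \sl
Let $X\subset S^4$ be a $2$-complex with $H^1(X;\Z)=0$ and
$H^2(X;\Z)\cong\Z^r$, and let $\pi=\pi_1(S^4\setminus X)$.
\begin{enumerate}
\item The group $\pi$ is finitely generated, it is normally generated by
the meridians of the faces, and $H_1(\pi)\cong\Z^r$.
\item If $y_1,\ldots,y_r\in\pi$ represent a basis of $H_1(\pi)$, then the
homomorphism from the free group $F$ on $y_1,\ldots,y_r$ induces
isomorphisms $F/\gamma_kF\cong\pi/\gamma_k\pi$ for all $k$.
\item Commuting elements of $\pi$ have linearly dependent classes in
$H_1(\pi)$. If $c\in\gamma_2\pi$ commutes with one of the elements $y_i$
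in {\rm (2)}, then $c\in\gamma_\omega\pi$.
\item Suppose a disk meets $X$ in a single interior point $p$, lying in a
face with meridian $\mu$, and let $d$ be the multiplicity at $p$. Then the
boundary of the disk is conjugate in $\bar\pi$ to $\mu^{\pm d}$.
\end{enumerate}
\end{lemma}

\noindent
{\em Proof.}
The complement of $X$ has the homotopy type of a finite complex, and
the meridians normally generate by general position. Alexander duality gives
$H_1(S^4\setminus X)\cong\Z^r$ and $H_2(S^4\setminus X)=0$, so
$H_2(\pi)=0$. This proves (1). By Stallings' theorem \cite{St}, a
homomorphism which is bijective on $H_1$ and surjective on $H_2$ induces
isomorphisms of all lower central quotients, and (2) follows.

By (2), $\bigoplus_k\gamma_k\pi/\gamma_{k+1}\pi$ is the free Lie ring on
$y_1,\ldots,y_r$, see \cite[Chapter 5]{MKS}. Its part of degree two is
$\Lambda^2H_1(\pi)$, which gives the first assertion of (3). The Lie ring
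embeds into the free associative ring, where the centralizer of $y_i$ is
$\Z[y_i]$. So $y_i$ commutes with no non-zero homogeneous Lie element of
degree $k\geq 2$. Therefore $c$ cannot lie in
$\gamma_k\pi\setminus\gamma_{k+1}\pi$ for any $k\geq 2$.

In (4), the boundary of a small star of $p$ meets $X$ in a knot. The
boundary of the disk is freely homotopic in $S^4\setminus X$ to a curve
in the complement of this knot, with linking number $\pm d$. The knot
group has cyclic abelianization, so its commutator subgroup equals
its $\gamma_\omega$, and dies in $\bar\pi$. \qed

\section{Extension of unitary representations} \label{extension}

In this section we prove the algebraic result underlying the obstruction.

\begin{theorem} \label{extend} \sl
Let $\pi$ be a finitely generated group, let $F$ be the free group on
$y_1,\ldots,y_r$, and suppose $\varphi\colon F\longrightarrow\pi$ induces
isomorphisms $F/\gamma_kF\cong\pi/\gamma_k\pi$ for all $k$. Then for any $n$
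and any $g_1,\ldots,g_r\in U(n)$ there is a homomorphism
$\rho\colon\pi\longrightarrow U(n)$ with $\rho(\varphi(y_i))=g_i$ for
all $i$.
\end{theorem}

\noindent
{\em Proof.}
We single out one component of the representation variety of $\pi$, and show
that it maps to $U(n)^r$ with odd degree. The degree is computed by the
standard localization argument of equivariant cohomology. All homology and
cohomology in this proof has $\Z/2$ coefficients.

\vspace{.2cm}

{\em The component of the trivial representation.}
Fix generators $h_1,\ldots,h_m$ of $\pi$, and regard $U(n)$ as a real
algebraic group. The functor $A\mapsto \mathrm{Hom}(\pi,U(n)(A))$ on
commutative $\R$-algebras is represented by a closed subscheme $\mathbf{R}$
of $U(n)^m$. Evaluation on $\varphi(y_1),\ldots,\varphi(y_r)$ is a morphism
$e\colon\mathbf{R}\longrightarrow U(n)^r$. It sends the trivial
representation $\theta$ to $1=(1,\ldots,1)$.

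Let $A$ be a finite-dimensional local $\R$-algebra with residue field $\R$.
The kernel of $U(n)(A)\longrightarrow U(n)(\R)$ is nilpotent, so by
hypothesis $\pi$ and $F$ have the same homomorphisms into it. Thus $e$ is a
bijection from the $A$-points lying over $\theta$ to those lying over $1$.
This holds for all such $A$, so $e$ induces an isomorphism of completed local
rings, and it is \'etale at $\theta$. In particular $\mathbf{R}$ is smooth
at $\theta$, of dimension $N=rn^2$, and only one irreducible component of
$\mathbf{R}$ passes through $\theta$.

Let $R_0$ be the set of real points of this component. It is a compact real
algebraic set of dimension $N$, invariant under conjugation by $U(n)$. By
the inverse function theorem, $e$ maps a neighborhood of $\theta$ in $R_0$
homeomorphically onto a neighborhood of $1$. We will prove that
$e(R_0)=U(n)^r$.

Let $O\subset R_0$ be the open set of representations whose image does not
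consist of diagonal matrices, and let
\[ Z=\{\rho\in R_0 \mid e(\rho)=1,\ \rho\neq\theta\}. \]
The set $Z$ is compact, since $\theta$ is isolated in $e^{-1}(1)$. A
diagonal representation factors through $H_1(\pi;\Z)$, which is generated by
the elements $\varphi(y_i)$. Hence $Z\subset O$.

\vspace{.2cm}

{\em A class vanishing near $Z$.}
Let $Q\cong(\Z/2)^n$ be the group of diagonal matrices with entries
$\pm 1$. It acts on $R_0$ and on $U(n)^r$ by conjugation, and $e$ is
equivariant. It also acts freely on $E=(S^L)^n$, the $i$-th sign acting
antipodally on the $i$-th factor. The quotient is $P=(\R P^L)^n$, with
\[ H^*(P)=(\Z/2)[t_1,\ldots,t_n]/(t_1^{L+1},\ldots,t_n^{L+1}). \]
For a $Q$-space $X$ put $X_Q=(X\times E)/Q$. This space fibers over $P$, and
we use the same letter for a class on $P$ and for its pull-back to $X_Q$.

Let $W$ be the real vector space of $m$-tuples of complex $n\times n$
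matrices with zero diagonal, on which $Q$ acts by conjugation. The top
Stiefel--Whitney class of the vector bundle $W_Q\longrightarrow P$ is
\[ w=\prod_{i<j}(t_i+t_j)^{4m}. \]
Take $L>\deg w$, so that $w\neq 0$. By Poincar\'e duality the generator
$\alpha$ of $H^{nL}(P)$ is a multiple of $w$. The off-diagonal parts of
$\rho(h_1),\ldots,\rho(h_m)$ define an equivariant map
$O\longrightarrow W\setminus 0$. So the pull-back of the bundle to $O_Q$
has a nowhere zero section, and
\begin{equation} \label{vanish}
\alpha=0\ \text{ in } H^{nL}(O_Q).
\end{equation}

\vspace{.2cm}

{\em The degree.}
Put $\cR=(R_0)_Q$ and $\cM=(U(n)^r)_Q$, and let
$f\colon\cR\longrightarrow\cM$ be induced by $e$. The space $\cM$ is a
closed connected manifold of dimension $D=N+nL$, and $\cR$ is a compact
semialgebraic set of the same dimension. A sufficiently fine semialgebraic
triangulation of $\cR$ lifts to one of $R_0\times E$. In a semialgebraic
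triangulation of a compact real algebraic set of dimension $D$, every
$(D-1)$-simplex is a face of an even number of $D$-simplices
(Borel and Haefliger \cite{BH}; see \cite[Section 11.1]{BCR}). Therefore the
sum of the $D$-simplices of $\cR$ is a cycle, representing a class
$[\cR]\in H_D(\cR)$.

The submanifold $P_1=\{1\}_Q$ of $\cM$ is a copy of $P$, of codimension $N$.
Let $\tau\in H^N(\cM,\cM\setminus P_1)$ be its Thom class. The preimage
$f^{-1}(P_1)$ is the disjoint union of the compact sets
$P_\theta=\{\theta\}_Q$ and $Z_Q$. By the Mayer--Vietoris sequence,
$f^*\tau=\tau_0+\tau_1$, where
\[ \tau_0\in H^N(\cR,\cR\setminus P_\theta),\qquad
\tau_1\in H^N(\cR,\cR\setminus Z_Q). \]
By (\ref{vanish}), $\alpha$ lifts to $H^{nL}(\cR,O_Q)$. The open sets $O_Q$
and $\cR\setminus Z_Q$ cover $\cR$, so $\tau_1\cup\alpha=0$ in $H^D(\cR)$.
On the other hand, $f$ maps a neighborhood of $P_\theta$ homeomorphically
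onto a neighborhood of $P_1$, compatibly with the projections to $P$. By
excision,
\[ \langle\tau\cup\alpha,f_*[\cR]\rangle=
\langle\tau_0\cup\alpha,[\cR]\rangle=
\langle\tau\cup\alpha,[\cM]\rangle=\langle\alpha,[P]\rangle=1. \]
Thus $f_*[\cR]\neq 0$. Since $H_D(\cM\setminus\mathrm{point})=0$, the map
$f$ is surjective, and so is $e\colon R_0\longrightarrow U(n)^r$. \qed

\vspace{.3cm}

The groups $\pi$ and $\bar\pi$ have the same lower central quotients. So
theorem \ref{extend}, applied to $\bar\pi$, and lemma \ref{complement} give
the following.

\begin{corollary} \label{extendX} \sl
Let $X\subset S^4$ and $y_1,\ldots,y_r\in\pi$ be as in lemma
\ref{complement}. For any $g_1,\ldots,g_r\in U(n)$ there is a homomorphism
$\rho\colon\bar\pi\longrightarrow U(n)$ with $\rho(y_i)=g_i$ for all $i$.
\end{corollary}

\begin{remark}
If $\pi$ has a presentation with $r$ more generators than relators, theorem
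\ref{extend} follows from the theorem of Gerstenhaber and Rothaus \cite{GR},
which is also proved by computing a degree. The complement of a $2$-complex
does not come with such a presentation, and this is why we use the
component $R_0$. The groups $\bar\pi$ above are parafree. The recent
preprints \cite{Pa1}, \cite{Pa2} establish strong finiteness properties of
finitely generated parafree groups; our argument is independent of them.
\end{remark}

\section{Obstructions via unitary representations} \label{obstructions}

We first show that a $2$-complex can force the multiplicity at a point to
be $\pm 1$. Let $J=[-1,1]^2\subset\R^2$, and let
$C=(J\times 0)\cup(0\times J)$ be the union of the two coordinate disks in
the $4$-ball $J\times J$.

\begin{lemma} \label{unit} \sl
There is a simply connected $2$-complex $\Lambda$, with
$C\subset\Lambda\subset J\times J$, such that for every embedding of
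$\Lambda$ into $S^4$ the two disks of $C$ meet with multiplicity $\pm 1$.
\end{lemma}

\noindent
{\em Proof.}
Let $u=(1,0)\in\R^2$. For $i=-1,0,1$, let $f_i\subset\R^2\times\R^2$ be the
cone on the circle $\partial J\times 0$ with apex $(0,iu)$. The union
$\Theta$ of these cones consists of three disks with a common boundary. Let
$\Sigma$ be the $2$-sphere formed by the disk $0\times 2J$ and the cone on
its boundary with apex $(3u,0)$. A point of the latter cone has the form
$(3su,(1-s)v)$ with $v\in\partial(2J)$. If its first coordinate lies in $J$,
then $s\leq 1/3$ and its second coordinate does not. As
$\Theta\subset J\times J$, the sphere $\Sigma$ meets $\Theta$ exactly in the
three apexes $(0,iu)$.

Shrink $\Theta\cup\Sigma$ into $J\times J$ by a homothety. Also place in
$J\times J$ a copy of $\Delta^{\times}$ whose double point is the origin, and
which coincides with $C$ near the origin. Triangulate $J\times J$ so that $C$,
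$\Theta$, $\Sigma$ and $\Delta^{\times}$ are subcomplexes, and let
$\Lambda$ be the $2$-skeleton.

Consider an embedding $\Lambda\subset S^4$. Near the origin, $f_0\cup\Sigma$
and $\Delta^{\times}$ both coincide with $C$, so the three have the same
multiplicity there. By lemma \ref{odd} it is odd.

Let $\pi=\pi_1(S^4\setminus\Theta)$. Lemma \ref{complement} applies, with
$r=2$. The link in $S^4$ of an edge of the common boundary of the disks
$f_i$ is a $2$-sphere meeting $\Theta$ in three points. So the three faces have
meridians satisfying $\mu_{-1}\mu_0\mu_1=1$, and any two of them
represent a basis of $H_1(\pi)$. Similarly, the punctured sphere
$\Sigma\setminus\Theta$ gives a relation $c_{-1}c_0c_1=1$. By lemma
\ref{complement}(4), $c_i$ is conjugate in $\bar\pi$ to $\mu_i^{d_i}$, where
$\pm d_i$ is the multiplicity at the apex of $f_i$. Comparing the two
relations in $H_1(\pi)$, we see that all $d_i$ are equal to one odd integer
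$d$.

Suppose $|d|\geq 3$. Let $g=\mathrm{diag}(e^{2\pi i/d},1)\in U(2)$, and let
$g'$ be a conjugate of $g^{-1}$ which is close to $g^{-1}$ but different
from it. Then $g^d=(g')^d=1$, while $(gg')^d\neq 1$. By corollary
\ref{extendX} there is a representation $\rho$ of $\bar\pi$ with
$\rho(\mu_{-1})=g$ and $\rho(\mu_0)=g'$. It kills $c_{-1}$ and $c_0$, and
hence $c_1$. But $\rho(c_1)$ is conjugate to $(gg')^{-d}$, a contradiction.
\qed

\begin{remark}
The use of $\Delta$ to force an odd linking number is taken from
\cite{FKT}. The second half of the proof excludes a relation among three
$d$-th powers. A closely related fact, that $a^rb^s$ is not a proper power
in the free group on $a,b$ when $r,s\neq 0$, underlies the examples in
\cite{AN}.
\end{remark}

\begin{definition} \label{presentation}
A {\em presentation with slopes} $\cP$ consists of letters
$x_1,\ldots,x_r$ and $z_1,\ldots,z_l$, where $0\leq l\leq r$, and of $r$
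non-empty words $R_1,\ldots,R_r$ in these letters and their inverses.
A {\em filling} $\sigma$ is a choice of a pair of coprime integers
$(p_i,q_i)$ for each $i\leq l$. The substitution
\begin{equation} \label{substitution}
x_i=y_i^{p_i},\quad z_i=y_i^{q_i}\quad (i\leq l),\qquad
x_i=y_i\quad (i>l)
\end{equation}
turns $R_1,\ldots,R_r$ into the relators of a balanced presentation
$\cP(\sigma)$ with generators $y_1,\ldots,y_r$. The group it presents is
denoted by $G_\sigma$.
\end{definition}

\begin{definition} \label{complex}
Let $Y_0$ be the wedge of $l$ tori and $r-l$ circles. The torus $T_i$
has the standard cell structure with $1$-cells $x_i,z_i$, and the circles
are $x_{l+1},\ldots,x_r$. Form $Y$ by attaching to $Y_0$ disks
$D_1,\ldots,D_r$ along the words $R_1,\ldots,R_r$. For each $j$, take a
$2$-sphere $S_j$ and identify one of its points with an interior point
$o_j$ of $D_j$. Identify a neighborhood of $o_j$ in $D_j\cup S_j$ with $C$,
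and glue in a copy of $\Lambda$ along $C$. The resulting $2$-complex is
denoted by $K_{\cP}$.
\end{definition}

Since $\Lambda$ is a fixed complex, a triangulation of $K_{\cP}$ can be
computed from $\cP$. Note also that $\pi_1(K_{\cP})\cong\pi_1(Y)$.

\begin{theorem} \label{obstruction} \sl
If $K_{\cP}$ embeds into $\R^4$, then there is a filling $\sigma$ such that
every finite-dimensional unitary representation of $G_\sigma$ is trivial.
\end{theorem}

\noindent
{\em Proof.}
Given an embedding $K_{\cP}\subset S^4$, let $X=S_1\cup\ldots\cup S_r$ and
$\pi=\pi_1(S^4\setminus X)$. The spheres are disjoint, so lemma
\ref{complement} applies. Since $Y_0$ is disjoint from $X$, we may regard the
letters $x_i,z_i$ as elements of $\pi$. The disk $D_j$ meets $X$ only at
$o_j$, and by lemma \ref{unit} the multiplicity there is $\pm 1$. By lemma
\ref{complement}(4), $R_j$ is conjugate in $\bar\pi$ to a meridian of $S_j$.
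Therefore
\begin{equation} \label{normalgen}
R_1,\ldots,R_r\ \text{ normally generate }\ \bar\pi .
\end{equation}

In particular, the classes of all the $x_i$ and $z_i$ generate
$H_1(\pi)\cong\Z^r$. For $i\leq l$, let $A_i\subset H_1(\pi)$ be the image of
$\pi_1(T_i)$. It is cyclic by lemma \ref{complement}(3). For $i>l$, let $A_i$
be generated by the class of $x_i$. These $r$ cyclic subgroups generate
$\Z^r$, so each is infinite and $H_1(\pi)$ is their direct sum.

For $i\leq l$, choose a basis $y_i,c_i$ of $\pi_1(T_i)\cong\Z^2$ such that
$y_i$ maps to a generator of $A_i$ and $c_i$ maps to zero. For $i>l$ put
$y_i=x_i$. Then $y_1,\ldots,y_r$ represent a basis of $H_1(\pi)$. By lemma
\ref{complement}(3), each $c_i$ is trivial in $\bar\pi$. So the equations
(\ref{substitution}) hold in $\bar\pi$, where $p_i$ and $q_i$ are the
exponents of $y_i$ in $x_i$ and $z_i$. These exponents are coprime, and they
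define a filling $\sigma$.

Let $\psi\colon G_\sigma\longrightarrow U(n)$ be a homomorphism. By corollary
\ref{extendX} there is $\rho\colon\bar\pi\longrightarrow U(n)$ with
$\rho(y_i)=\psi(y_i)$ for all $i$. Then $\rho(R_j)=1$ for all $j$. By
(\ref{normalgen}), $\rho$ is trivial, and hence so is $\psi$. \qed

\vspace{.3cm}

We now turn to the construction of embeddings. Recall that a balanced
presentation is {\em Andrews--Curtis trivial} if its relators can be
transformed into the generators by the following moves: inverting or
conjugating a relator, and multiplying one relator by another. Using these
moves, a relator may be replaced by any word which is equal to it modulo
the other relators. An orientable $5$-dimensional handlebody with one
$0$-handle, and with $1$- and $2$-handles forming an Andrews--Curtis trivial
presentation, is a $5$-ball \cite{AC}.

\begin{theorem} \label{embedding} \sl
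Let $\sigma$ be a filling of $\cP$. If $G_\sigma$ is perfect, then $K_{\cP}$
embeds into a PL homology $4$-sphere. If $\cP(\sigma)$ is Andrews--Curtis
trivial, then $K_{\cP}$ embeds into $\R^4$.
\end{theorem}

\noindent
{\em Proof.}
For $i\leq l$, identify $T_i$ with the boundary of a solid torus in which
$x_i$ and $z_i$ represent $p_i$ and $q_i$ times the core. The wedge of these
solid tori and of the circles $x_{l+1},\ldots,x_r$ embeds into $\R^3$. Its
regular neighborhood $V$ is a handlebody of genus $r$ containing $Y_0$, and
the map $\pi_1(Y_0)\longrightarrow\pi_1(V)$ is given by
(\ref{substitution}).

Consider $Y_0$ as a subset of $V\times 0$ in the $4$-dimensional
$1$-handlebody $V\times[-1,1]$. A regular neighborhood in $V$ of the
$1$-skeleton of $Y_0$ consists of a $0$-handle $h^0$ and one $1$-handle for
each letter. Draw in it a link $L$ of $r$ components, whose $j$-th component
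runs through the $1$-handles, parallel to their cores, as prescribed by
$R_j$. The link $L\times 1$ is joined to the $1$-skeleton by an embedded
mapping cylinder in $V\times[0,1]$. Indeed, over the $1$-handles we join each
strand to the core by a straight strip. In $h^0\times[0,1]$ we then take the
cone, with apex at the vertex of $Y_0$, on the ends of these strips together
with the arcs of $(L\cap h^0)\times 1$.

Attach $2$-handles to $V\times[-1,1]$ along $L\times 1$, with any framings,
and call the result $H$. The complex $Y_0$, the mapping cylinder and the
cores of the $2$-handles form a copy of $Y$ in $H$. The cocore of the $j$-th
$2$-handle meets $Y$ only at the center of the handle, which we take to be
$o_j$. In the double $M=\partial(H\times I)$ of $H$, the cocores double to
disjoint spheres $S_j$. Each $o_j$ has a product neighborhood $J\times J$
which meets $Y\cup S_1\cup\ldots\cup S_r$ in $C$. Inserting a copy of
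$\Lambda$ into each of these balls gives an embedding $K_{\cP}\subset M$.

The $5$-dimensional handlebody $H\times I$ has presentation $\cP(\sigma)$. If
$G_\sigma$ is perfect, then $H\times I$ is acyclic, because the presentation
is balanced, and so $M$ is a homology sphere. If $\cP(\sigma)$ is
Andrews--Curtis trivial, then $H\times I$ is a ball and $M=S^4$. \qed

\section{Examples} \label{examples}

The simplest examples have $l=0$, so that there is only one filling.

\begin{theorem} \label{icosahedral} \sl
Let $\cP$ be the presentation $\langle x,y\mid x^3=(xy)^2,\
y^5=(xy)^2\rangle$. Then $H_1(K_{\cP};\Z)=0$, and $K_{\cP}$ embeds into a
homology $4$-sphere but not into $\R^4$.
\end{theorem}

\noindent
{\em Proof.}
This is a presentation of the binary icosahedral group, which is a
non-trivial perfect subgroup of $SU(2)$. Apply theorems \ref{obstruction} and
\ref{embedding}. \qed

\begin{remark} \label{invisible}
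Neither Van Kampen's obstruction nor the obstructions of \cite{Kr} can
detect a subcomplex $K$ of a triangulated homology $4$-sphere $M$. Indeed,
the space of pairs of distinct points of $M\setminus\mathrm{point}$ has the
cohomology of $S^3$. Its quotient by $\Z/2$ is finite-dimensional, so the
generator of $H^4(\R P^\infty;\Z)$ pulls back to zero there. Van Kampen's
obstruction is the pull-back of this class. If also $H_1(K;\mathbb{Q})=0$,
the proof in \cite[Section 3]{Kr} that $0\in o_m(K)$ for all $m$ applies to a
regular neighborhood of $K$ in $M$, since it uses only duality.
\end{remark}

We now encode Diophantine equations. By introducing auxiliary unknowns, any
polynomial equation over $\Z$ can be rewritten as a finite system $\cS$, in
unknowns $n_1,\ldots,n_k$, of equations of the forms
\[ n_i=1,\qquad n_i+n_j=n_m,\qquad n_in_j=n_m. \]
By Matiyasevich's theorem \cite{Ma}, no algorithm decides whether such a
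system has an integer solution.

The arithmetic will take place in the trefoil group
$\Gamma=\langle a,b\mid aba=bab\rangle$, in the abelian subgroup generated
by $a$ and the central element $h=(ab)^3$. We identify $SU(2)$ with the unit
quaternions. The representations in the following lemma are classical, see
\cite{Kl}.

\begin{lemma} \label{trefoil} \sl
For any integers $(\alpha,\beta)\neq(0,0)$ there is a homomorphism
$\rho\colon\Gamma\longrightarrow SU(2)$ such that $\rho(a^\alpha
h^\beta)=\qi$ and $\rho(a)=e^{\qi\theta}$ for some real $\theta$. In
particular, $a$ and $h$ generate a copy of $\Z^2$.
\end{lemma}

\noindent
{\em Proof.}
If $\alpha+6\beta\neq 0$, send both $a$ and $b$ to $e^{\qi\theta}$, where
$(\alpha+6\beta)\theta=\pi/2$. Otherwise $|\alpha|\geq 6$. The group $\Gamma$
has the presentation $\langle\xi,\eta\mid\xi^2=\eta^3\rangle$, with
$\xi=aba$, $\eta=ab$, $a=\eta^{-1}\xi$ and $h=\xi^2$. For unit imaginary
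quaternions $\mathbf{u},\mathbf{v}$, send $\xi$ to $\mathbf{u}$ and $\eta$ to
$e^{\mathbf{v}\pi/3}$. Then $h$ maps to $-1$, and the image of $a$ has real
part $\frac{\sqrt3}{2}\langle\mathbf{u},\mathbf{v}\rangle$. After
conjugation we obtain, for each $\theta\in[\pi/6,5\pi/6]$, a representation
with $\rho(a)=e^{\qi\theta}$ and $\rho(a^\alpha h^\beta)=(-1)^\beta
e^{\qi\alpha\theta}$. Since $\alpha\theta$ ranges over an interval of length
at least $4\pi$, the latter element equals $\qi$ for some $\theta$. \qed

\vspace{.3cm}

Given $\cS$, we define pairs of letters $(x_i,z_i)$, $i=1,\ldots,l$, a
{\em base word} $U_i$ for each pair, and a list of {\em test words}. Below,
$h$ abbreviates the word $(ab)^3$. The first $k$ pairs correspond to the
unknowns, and have base word $h$. Each equation of $\cS$ contributes as
follows.
\begin{itemize}
\item The equation $n_i=1$ gives the test word $z_ih^{-1}$.
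\item The equation $n_i+n_j=n_m$ gives the test word $z_iz_jz_m^{-1}$.
\item The equation $n_in_j=n_m$ gives three new pairs, with base words $a$,
$ah$ and $az_j$. Denoting their second letters by $z$, $z'$ and $z''$, it also
gives the two test words $zz_i(z')^{-1}$ and $zz_m(z'')^{-1}$.
\end{itemize}
Note that $U_i$ involves only $a$, $b$ and letters $z_j$ with $j<i$. Denote
the test words by $w_1,\ldots,w_t$.

For $q=(q_1,\ldots,q_l)\in\Z^l$, the successive substitutions
$z_i=U_i^{q_i}$ turn each $w_j$ into an element $w_j(q)$ of the subgroup
$\langle a,h\rangle$ of $\Gamma$.

\begin{lemma} \label{tests} \sl
The system $\cS$ has an integer solution if and only if there is $q\in\Z^l$
such that $w_j(q)=1$ for all $j$.
\end{lemma}

\noindent
{\em Proof.}
Put $n_i=q_i$ for $i\leq k$. The test words of the first two kinds become
$h^{n_i-1}$ and $h^{n_i+n_j-n_m}$. For an equation of the third kind, let
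$\kappa,\kappa',\kappa''$ be the exponents of the three new pairs. Its test
words become
\[ a^{\kappa-\kappa'}h^{n_i-\kappa'}\qquad\text{and}\qquad
a^{\kappa-\kappa''}h^{n_m-n_j\kappa''}. \]
They are both trivial exactly when $\kappa=\kappa'=\kappa''=n_i$ and
$n_in_j=n_m$. \qed

\vspace{.3cm}

The next step is in the spirit of the Adian--Rabin construction: we add
relators which make the group collapse when the test words are trivial. Let
$\cP_{\cS}$ be the presentation with slopes which has the $l$ pairs
$(x_i,z_i)$, further unpaired letters $a$, $b$ and $s_{jc}$
($1\leq j\leq t$, $1\leq c\leq 4$), and the relations
\begin{align}
aba&=bab, \label{r1}\\
x_i&=U_i && (1\leq i\leq l), \label{r2}\\
w_js_{jc}w_j&=s_{jc}w_js_{jc} && (1\leq j\leq t,\ 1\leq c\leq 4),
\label{r3}\\
a&=v_1v_2\cdots v_t, \label{r4}
\end{align}
where
\[ v_j=(s_{j1}s_{j2}s_{j1}^{-1})(s_{j3}s_{j4}s_{j3}^{-1})^{-1}. \]
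There are $r=l+4t+2$ relations, as definition \ref{presentation} requires.
Write $\sigma(q)$ for the filling given by the pairs $(1,q_i)$.

\begin{lemma} \label{dichotomy} \sl
The presentation $\cP_{\cS}$ has the following properties.
\begin{enumerate}
\item The group $G_\sigma$ is perfect if and only if $p_i=\pm 1$ for all $i$.
\item If $w_j(q)=1$ for all $j$, then $\cP_{\cS}(\sigma(q))$ is
Andrews--Curtis trivial.
\item If $w_j(q)\neq 1$ for some $j$, then $G_{\sigma(q)}$ has a non-trivial
representation in $SU(2)$.
\end{enumerate}
\end{lemma}

\noindent
{\em Proof.}
In the abelianization, (\ref{r3}) says that $s_{jc}=w_j$, so each $v_j$
vanishes. Then (\ref{r4}) and (\ref{r1}) kill $a$ and $b$. The remaining
relations (\ref{r2}) form a triangular system in $y_1,\ldots,y_l$, with
diagonal entries $p_1,\ldots,p_l$. This proves (1).

For the filling $\sigma(q)$, the relations (\ref{r1}) and (\ref{r2}) present
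the group $\Gamma$ on the generators $a,b,y_1,\ldots,y_l$, and $w_j$
represents $w_j(q)$. Suppose all $w_j(q)$ are trivial. Using (\ref{r1}) and
(\ref{r2}) we may delete $w_j$ from (\ref{r3}), which then becomes
$s_{jc}=1$. Using these relations we replace (\ref{r4}) by $a=1$, and then
(\ref{r1}) by $b=1$. Finally we replace the relations (\ref{r2}) by $y_i=1$,
in order of increasing $i$. This proves (2).

Suppose now that $w_\nu(q)\neq 1$. Lemma \ref{trefoil} gives a representation
$\rho$ of $\Gamma$ with $\rho(w_\nu)=\qi$ and $\rho(a)=e^{\qi\theta}$. We
extend it to $G_{\sigma(q)}$. For $j\neq\nu$ put $\rho(s_{jc})=\rho(w_j)$ for
all $c$. Then (\ref{r3}) holds for these $j$, and $\rho(v_j)=1$.

For $j=\nu$ we use the identity $ss's=s'-2\langle s,s'\rangle s$, valid for
unit imaginary quaternions $s,s'$. Consider the circle
\[ \Omega=\{-\tfrac12\qi+\tfrac{\sqrt3}{2}e^{\qi\phi}\qj\mid\phi\in\R\}. \]
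Each $s\in\Omega$ satisfies $\qi s\qi=s+\qi=s\qi s$. So (\ref{r3}) holds for
any choice of the four elements $\rho(s_{\nu c})$ in $\Omega$. Inner products
of points of $\Omega$ fill the interval $[-1/2,1]$, so there are
$s,s'\in\Omega$ with $\langle s,s'\rangle=1/2$. For such a pair,
$ss's^{-1}=s-s'$ is a unit imaginary quaternion orthogonal to $\qi$. Rotating
the pair about the $\qi$-axis, we obtain in this way every element
$e^{\qi\phi}\qj$. Thus we can arrange that
$\rho(v_\nu)=(e^{\qi\theta}\qj)\qj^{-1}=\rho(a)$, and then (\ref{r4}) holds.
The resulting representation is non-trivial, since $\rho(w_\nu)=\qi$. \qed

\vspace{.3cm}

Denote by $K_{\cS}$ the $2$-complex associated to $\cP_{\cS}$ by definition
\ref{complex}.

\begin{theorem} \label{main} \sl
The complex $K_{\cS}$ PL embeds into $\R^4$ if and only if $\cS$ has an
integer solution, and it always embeds into a homology $4$-sphere.
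Consequently, no algorithm decides whether a finite simplicial $2$-complex
PL embeds into $\R^4$, even among complexes which embed into a homology
$4$-sphere.
\end{theorem}

\noindent
{\em Proof.}
By lemma \ref{dichotomy}(1), $G_{\sigma(0)}$ is perfect, so $K_{\cS}$ embeds
into a homology sphere by theorem \ref{embedding}. If $\cS$ has a solution,
then lemmas \ref{tests} and \ref{dichotomy}(2) provide an Andrews--Curtis
trivial filling, and $K_{\cS}$ embeds into $\R^4$ by theorem \ref{embedding}.

Conversely, suppose $K_{\cS}$ embeds into $\R^4$, and let $\sigma$ be the
filling given by theorem \ref{obstruction}. The group $G_\sigma$ has no
non-trivial homomorphism to $U(1)$, so it is perfect, and all $p_i$ are
$\pm 1$. Replacing some of the generators $y_i$ by their inverses, we may
assume that $\sigma=\sigma(q)$ for some $q$. By lemma \ref{dichotomy}(3) all
$w_j(q)$ are trivial, and by lemma \ref{tests} the system $\cS$ has a
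solution. Since $K_{\cS}$ is computable from $\cS$, the last assertion
follows from Matiyasevich's theorem. \qed

\vspace{.3cm}

The first part of the next corollary says that no sequence of obstructions
is complete, provided that its members can be evaluated by an algorithm. The
second part concerns the refinement complexity studied in \cite{FK}, and
answers a question raised in \cite{AK}.

\begin{corollary} \label{consequences} \sl
\begin{enumerate}
\item The set of finite $2$-complexes which do not PL embed into $\R^4$ is
not recursively enumerable.
\item There is no computable function $f$ such that every $2$-complex which
has $n$ simplices and PL embeds into $\R^4$ has a linearly embeddable
subdivision with at most $f(n)$ simplices.
\item For each $d\geq 4$, PL embeddability of finite $(d-2)$-dimensional
complexes into $\R^d$ is undecidable.
\end{enumerate}
\end{corollary}

\noindent
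{\em Proof.}
For given $K$ and $m$, the existence of a subdivision of $K$ which has at most
$m$ simplices and embeds linearly into $\R^4$ is a first-order statement about
real numbers. It is therefore decidable, by Tarski's theorem. So the
embeddable complexes are recursively enumerable, and the failure of either (1)
or (2) would contradict theorem \ref{main}.

A complex $K$ of dimension less than $d$ embeds into $\R^d$ if and only if
the cone on $K$ embeds into $\R^{d+1}$. In one direction, take the cone on
$S^d$; in the other, take the link of the apex. Thus (3) follows from theorem
\ref{main} by induction on $d$. \qed

\section{A note on topological embeddings} \label{top}

The proof of theorem \ref{obstruction} uses the PL hypothesis in an essential
way. For a wild embedding of $X$, Alexander duality and Stallings' theorem
still apply, but $\pi_1(S^4\setminus X)$ need not be finitely generated, and
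parts (1) and (4) of lemma \ref{complement} are no longer available. We do
not know whether the complex of theorem \ref{icosahedral} embeds
topologically into $\R^4$. If it does, then PL and topological embeddability
differ for $2$-complexes in $\R^4$. If, on the other hand, theorem
\ref{obstruction} holds for topological embeddings, then the proof of theorem
\ref{main} shows that the topological problem is undecidable too.

Finally, the tori which carry the unknown exponents give the complexes
$K_{\cS}$ a positive first Betti number. So, while theorem \ref{icosahedral}
concerns the class $H_1(K;\mathbb{Q})=0$ considered in \cite{Kr}, theorem
\ref{main} does not prove undecidability within that class. By theorems
\ref{obstruction} and \ref{embedding}, it would suffice to know that, among
balanced presentations of perfect groups, no algorithm separates the
Andrews--Curtis trivial ones from those with a non-trivial finite quotient.
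This would be a strengthening of the undecidability of triviality for
balanced presentations proved in \cite{MV}.

\begin{thebibliography}{99}

\bibitem{AC} J. J. Andrews and M. L. Curtis, {\em Free groups and
handlebodies}, Proc. Amer. Math. Soc. 16 (1965), 192--195.

\bibitem{AK} G. Arone and V. Krushkal, {\em Embedding obstructions in $\R^d$
from the Goodwillie--Weiss calculus and Whitney disks}, arXiv:2101.10995.

\bibitem{AN} G. Avramidi and T. T. Nguyen Phan, {\em Fungible obstructions to
embedding $2$-complexes}, arXiv:2105.10984.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\em Real Algebraic
Geometry}, Springer, 1998.

\bibitem{BH} A. Borel and A. Haefliger, {\em La classe d'homologie
fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961),
461--513.

\bibitem{FWZ} M. Filakovsk\'y, U. Wagner and S. Zhechev, {\em Embeddability of
simplicial complexes is undecidable}, Proc. ACM--SIAM Symposium on Discrete
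Algorithms (2020), 767--785.

\bibitem{FK} M. Freedman and V. Krushkal, {\em Geometric complexity of
embeddings in $\R^d$}, arXiv:1311.2667.

\bibitem{FKT} M. H. Freedman, V. S. Krushkal and P. Teichner, {\em Van Kampen's
embedding obstruction is incomplete for $2$-complexes in $\R^4$}, Math. Res.
Lett. 1 (1994), 167--176.

\bibitem{GR} M. Gerstenhaber and O. S. Rothaus, {\em The solution of sets of
equations in groups}, Proc. Nat. Acad. Sci. U.S.A. 48 (1962), 1531--1533.

\bibitem{KS} R. Karasev and A. Skopenkov, {\em Some `converses' to intrinsic
linking theorems}, arXiv:2008.02523.

\bibitem{Kl} E. P. Klassen, {\em Representations of knot groups in $SU(2)$},
Trans. Amer. Math. Soc. 326 (1991), 795--828.

\bibitem{Kr} V. S. Krushkal, {\em Embedding obstructions and $4$-dimensional
thickenings of $2$-complexes}, Proc. Amer. Math. Soc. 128 (2000), 3683--3691.

\bibitem{MV} J. P. MacManus and V. Vankov, {\em Undecidability in two-relator
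presentations and four-manifolds}, arXiv:2612.23192.

\bibitem{MKS} W. Magnus, A. Karrass and D. Solitar, {\em Combinatorial Group
Theory}, Interscience, 1966.

\bibitem{Ma} Yu. V. Matiyasevich, {\em The Diophantineness of enumerable sets},
Dokl. Akad. Nauk SSSR 191 (1970), 279--282.

\bibitem{MSTW} J. Matou\v{s}ek, E. Sedgwick, M. Tancer and U. Wagner,
{\em Embeddability in the $3$-sphere is decidable}, J. ACM 65 (2018).

\bibitem{MTW} J. Matou\v{s}ek, M. Tancer and U. Wagner, {\em Hardness of
embedding simplicial complexes in $\R^d$}, J. Eur. Math. Soc. 13 (2011),
259--295.

\bibitem{Sk} A. Skopenkov, {\em Extendability of simplicial maps is
undecidable}, arXiv:2008.00492.

\bibitem{St} J. Stallings, {\em Homology and central series of groups},
J. Algebra 2 (1965), 170--181.

\bibitem{VK} E. R. van Kampen, {\em Komplexe in euklidischen R\"aumen}, Abh.
Math. Sem. Univ. Hamburg 9 (1933), 72--78 and 152--153.

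\bibitem{Pa1} {\em The Strong Parafree Conjecture and the Baumslag--Mikhailov
Problem}, preprint, arXiv:2612.22867.

\bibitem{Pa2} {\em Pronilpotent completions of groups and concordance theory},
preprint, arXiv:2612.34007.

\end{thebibliography}

\end{document}
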